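\documentclass{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\as}{as}

\title{Finiteness of complex slice disks in the four-ball}
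\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a knot in the 3-sphere bounds only finitely many complex disks in the 4-ball, up to smooth isotopy. The same holds for symplectic disks, and for systems of disjoint symplectic disks bounded by a fixed transverse link, up to smooth isotopy rel boundary. The corresponding statements are known to fail for complex annuli and for ribbon disks.

The proof has two parts. Using subsurface projections, we show that the braided disks with a given boundary fall into finitely many classes under twisting along fibered tori. Using the Thom conjecture and punctured holomorphic curves, we show that each such torus bounds a solid torus in the complement of the disks, so that twisting has no effect.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By work of Rudolph \cite{Rud83} and Boileau--Orevkov \cite{BO}, the links that bound smooth complex curves in the 4-ball are the closures of quasipositive braids, and the curves are described by factorizations of these braids into positive half-twists. The boundary determines the Euler characteristic of such a curve, but it does not determine the curve. Baykur and Van Horn-Morris \cite{BVHM} found transverse links that bound infinitely many distinct complex annuli, and others that bound infinitely many complex curves of genus one.

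In this work, we prove that there are no such families of disks. A \emph{filling} of a positively transverse link $K$ in the standard contact 3-sphere is a properly embedded symplectic surface in the standard $B^4$, transverse to $S^3$, with oriented boundary $K$. Every smooth complex curve transverse to $S^3$ is a filling of its boundary. A \emph{disk filling} is a filling all of whose components are disks.

\begin{theorem}\label{thm:main}
A transverse link in the standard 3-sphere has only finitely many disk fillings, up to smooth isotopy rel boundary.
\end{theorem}

\subsection{Scientific context}
Finiteness was previously known for special boundaries. Eliashberg \cite{Eli} proved uniqueness for the standard transverse unknot. Orevkov \cite{Ore} proved that a 3-braid has finitely many quasipositive factorizations up to Hurwitz moves. Li--Li--Sun \cite{LLS} recently proved uniqueness for links of plane curve singularities. Orevkov's theorem does not extend to more strands, since the examples of \cite{BVHM} are 4-braids.

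Disk fillings are often not unique. Hayden \cite{Hay} constructed pairs of complex disks with a common boundary that are topologically but not smoothly isotopic. Li and Tange \cite{LT} found Legendrian knots with arbitrarily many smoothly distinct Lagrangian disks, and Lagrangian disks can be perturbed to symplectic ones \cite{Eli}. Without the geometric constraint, infinite families do occur. Meier and Zupan \cite{MZ} gave knots bounding infinitely many non-isotopic ribbon disks, and an infinite family of exotic slice disks appears in \cite{GHKP}.

The analogous finiteness statement for Stein fillings is also false. Baykur \cite{Bay} found planar contact 3-manifolds with infinitely many Stein fillings, and Ozbagci \cite{Ozb} showed that the fillings can all be rational homology balls.

\subsection{Main results}
These examples leave the following case open.

\begin{question}\label{qn:main}
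Can a knot bound infinitely many smoothly non-isotopic complex disks in the 4-ball? In particular, is there an infinite exotic family of complex disks?
\end{question}

Theorem~\ref{thm:main} gives a negative answer when the transverse boundary is fixed. The answer is the same if only the knot type is fixed.

\begin{corollary}\label{cor:knot}
For each smooth knot type, the complex or symplectic disks in $B^4$ whose boundary is a transverse knot of that type fall into finitely many smooth isotopy classes.
\end{corollary}

We work with braided surfaces in the bidisk. A \emph{tube} for such a surface is a family of disks in the fibers, enclosing some of the sheets, over an immersed annulus in the base. Rotating the contents of a tube gives a new braided surface with the same boundary (Def.~\ref{def:tube}). This is a braided form of Luttinger surgery \cite{Lut,ADK}. Partial conjugation of a factorization by a Dehn twist, a standard source of infinite families, is a special case. The first half of the proof shows that it produces nothing new for disks.

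\begin{theorem}\label{thm:twist}
Let $D$ be a braided surface whose components are disks. Any surface obtained by twisting $D$ along a tube is smoothly isotopic to $D$ rel boundary.
\end{theorem}

We use the disk hypothesis in three ways. Cutting $D$ along the tube leaves a forest of disks, and a leaf of this forest shows that a certain framing defect is an integer. The Thom conjecture then shows that the defect is zero, by an argument like Rudolph's proof of the slice-Bennequin inequality \cite{Rud93}. Finally, a subdisk of $D$ serves as the domain of a nonlinear Riemann--Hilbert problem of the kind studied by Forstneri\v{c} \cite{For}. We degenerate its solution, in the manner of Mori's bend-and-break, to a circle of holomorphic planes sweeping out a solid torus disjoint from $D$. The construction of solid tori by stretching the neck around a Lagrangian torus is due to Dimitroglou Rizell--Goodman--Ivrii \cite{DGI}. Our task is to keep the solid torus away from $D$.

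The second half of the proof shows that the monodromy can be bounded by twisting (Prop.~\ref{prop:bounded}). This is a shortening argument in the spirit of Rips--Sela \cite{RS}, carried out one subsurface at a time with the tools of Masur--Minsky \cite{MM1,MM2}. A related finiteness theorem, for surface bundles without essential tori, is due to Bowditch \cite{Bow}.

Our results concern smooth isotopy. We do not prove finiteness up to symplectic isotopy; see Section~\ref{sec:questions}.

\section{Background on braided surfaces, holomorphic curves, and curve graphs}

Throughout, $\Delta$ and $\DD$ are copies of the closed unit disk, $(z,w)$ are coordinates on $\Delta\times\C$, and $\pi(z,w)=z$. We write $X=\interior\Delta\times\C$ and $S^1=\R/2\pi\Z$.

\subsection{Braided surfaces}
A \emph{braided surface} of degree $n$ is a compact, oriented, properly embedded surface $D\subset\Delta\times\C$ on which $\pi$ is an orientation-preserving $n$-fold branched covering. We require that the critical values be distinct interior points, and that near each branch point $D$ be a complex curve $z-z_0=c(w-w_0)^2$. Thus all branch points are simple and positive. We call $D$ a \emph{braided disk system} if its components are disks.

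The boundary of $D$ is a closed braid, whose exponent sum is the number of branch points. Two braided surfaces with the same boundary, critical values, and braid monodromy are isotopic rel boundary.

We identify $\C$ with an open disk and round corners, so that braided surfaces lie in a 4-ball $B$. The next result comes from the argument of Boileau--Orevkov. A detailed treatment with fixed boundary is in \cite[Secs.~13--14]{LLS}.

\begin{theorem}[\cite{BO,LLS}]\label{thm:braiding}
Let $K$ be transversely isotopic to the closed braid $\beta$. For each filling $F$ of $K$ there are a braided surface $D$ with boundary $\beta$ and an orientation-preserving diffeomorphism $(B^4,F)\to(B,D)$ whose restriction to $S^3$ does not depend on $F$.
\end{theorem}

\begin{lemma}\label{lem:shrink}
If a diffeomorphism $\Phi$ of the 4-ball is the identity on the boundary, then every properly embedded surface $F$ is smoothly isotopic to $\Phi(F)$ rel boundary.
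\end{lemma}

\begin{proof}
Isotope $\Phi$ to be the identity near the boundary. Conjugating by an isotopy that shrinks an interior ball moves its support into a small ball disjoint from $F$.
\end{proof}

We also use the symplectic Thom conjecture \cite{OS} in the following form. If $F\subset S^2\times S^2$ is a closed, connected, smoothly embedded oriented surface of bidegree $(j,c)$ with $j,c\geq1$, then
\begin{equation}\label{eq:thom}
\chi(F)\leq 2j+2c-2jc.
\end{equation}

\subsection{Punctured holomorphic curves}\label{sec:sft}
Let $T$ be a Lagrangian torus for an exact symplectic form $\omega$ on $X$. Suppose that near $T$ there are coordinates $(s,\theta,p,q)\in S^1\times S^1\times\R^2$ with $T=\{p=q=0\}$ and $\omega=ds\wedge dp+d\theta\wedge dq$. Put $\rho=\sqrt{p^2+q^2}$. Let $J$ be a tame almost complex structure on $X\setminus T$ satisfying
\begin{equation}\label{eq:cyl}
J\partial_s=\rho\,\partial_p,\qquad J\partial_\theta=\rho\,\partial_q
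\end{equation}
near $T$. Then $X\setminus T$ has a negative cylindrical end modeled on the unit cotangent bundle of the flat torus. We refer to \cite{DGI,CM18} for this setting, and to \cite{BEHWZ,CM05,Abb} for the compactness theorems.

By a \emph{curve} we mean a nonconstant finite-energy $J$-holomorphic map $u$ from a punctured sphere to $X\setminus T$, whose image has compact closure in $X$. Each end converges to a closed geodesic of $T$. If this geodesic, oriented as boundary, has class $(a,b)$, then $(p,q)/\rho\to(a,b)/\sqrt{a^2+b^2}$ along the end. The \emph{class} of $u$ is the sum of these classes in $H_1(T)=H_2(X,T)$. We write $\mu(u)$ for its Maslov index.

Regular simple curves with $h$ labeled ends in given classes form a smooth manifold $\M$ of dimension $h-2+\mu$. The geodesics in each class form a circle, so there is a smooth asymptotic map $\as:\M\to(S^1)^h$. Let $c(u)$ be the number of critical points of $u$, counted with multiplicity. The tangent lines of $u$ extend over the critical points to a line bundle $T_u\subset u^*TX$, with quotient $N_u$. The normal component of a vector in $T_u\M$ solves a linear Cauchy--Riemann equation on $N_u$. We need the following cases of Wendl's results \cite[Thm.~3 and Prop.~2.2]{Wen}.

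\begin{enumerate}
\item[(H-1)] The vectors with zero normal component form a subspace $K_u\subset\ker d(\as)$ of dimension $2c(u)$.
\item[(H-2)] Put $d(u)=\mu(u)/2-1-c(u)$. The map $\as$ is a submersion at $u$ if and only if $d(u)\geq0$. In that case, the normal components of the vectors in $\ker d(\as)$ form a space of dimension $2d(u)$, and each nonzero one has at most $d(u)-1$ zeros.
\item[(H-3)] If $u$ is an immersed plane with $\mu(u)=2$, then the normal component of a nonzero vector in $T_u\M$ has no zeros.
\end{enumerate}
For (H-2), note that fixing the asymptotic geodesics makes every puncture odd. The constrained normal operator then has index $2d(u)$ and adjusted Chern number $d(u)-1$.

\begin{lemma}\label{lem:sard}
Let $f$ be a proper smooth map between manifolds without boundary, whose target is connected and has dimension $d$. If $df$ has rank $d$ somewhere and rank $d-1$ nowhere, then $f$ is onto.
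\end{lemma}

\begin{proof}
The set of critical values is closed, and has Hausdorff dimension at most $d-2$ by \cite[Thm.~3.4.3]{Fed}. Its complement is therefore connected and dense. The image of $f$ meets this complement in a nonempty open and closed subset. Since the image is closed, it is everything.
\end{proof}

\subsection{Curve graphs}\label{sec:curvegraphs}
Let $S$ be a sphere with $n+1\geq4$ punctures. A \emph{domain} is an isotopy class of essential connected subsurfaces other than pairs of pants. We allow $S$ itself and nonperipheral annuli. Two domains \emph{overlap} if they are neither disjoint nor nested. We write $\mathcal C(Y)$ for the curve graph of a domain $Y$, and $d_Y$ for the distance between subsurface projections of markings or multicurves. Markings are complete and clean, as in \cite{MM2}. There is a constant $E=E(n)$ for which the following hold.

\begin{enumerate}
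\item[(C-1)] Each $\mathcal C(Y)$ is $E$-hyperbolic, and pseudo-Anosov maps of $Y$ have stable translation length at least $1/E$ \cite{MM1}.
\item[(C-2)] If $Y\subsetneq Z$ and the endpoints of a geodesic in $\mathcal C(Z)$ have $d_Y>E$, then some vertex of the geodesic misses $Y$ \cite{MM2}.
\item[(C-3)] If $Y$ and $Z$ overlap, then $\min\{d_Y(\nu,\partial Z),d_Z(\nu,\partial Y)\}\leq E$ for each marking $\nu$ \cite{Beh}.
\item[(C-4)] For each $C$ there is an $N$ with this property. If $d_Y(\nu,\nu')\geq E$ for $N$ distinct domains $Y$, then one of them is properly contained in a domain $Z$ with $d_Z(\nu,\nu')\geq C$ \cite[Lem.~2.5]{BHS}.
\item[(C-5)] Given $\nu$ and $C$, only finitely many $g\in\Mod(S)$ satisfy $d_Y(\nu,g\nu)\leq C$ for all $Y$ \cite{MM2}.
\end{enumerate}

\section{Tubes for braided disk systems}\label{sec:tubes}

\subsection{Tubes and twisting}

\begin{definition}\label{def:tube}
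A \emph{tube} for a braided surface $D$ is an embedding
\[
S^1\times[-1,1]\times\DD\to X,\qquad (s,p,\zeta)\mapsto\big(\gamma_p(s),\varphi_{s,p}(\zeta)\big),
\]
such that
\begin{itemize}
\item $(s,p)\mapsto\gamma_p(s)$ is an orientation-preserving immersion into the set of regular values of $\pi|_D$,
\item each $\varphi_{s,p}$ preserves orientation, and
\item $D$ meets each disk $\{(s,p)\}\times\DD$ in $m\geq1$ points, all in its interior.
\end{itemize}
Let $\psi:[-1,1]\to[0,1]$ be a smooth function equal to $0$ near $-1$ and to $1$ near $1$. For $k,l\in\Z$, the \emph{$(k,l)$-twist} of $D$ is obtained by replacing the part of $D$ in the tube with its image under
\[
(s,p,\zeta)\mapsto\big(s+2\pi k\psi(p),\,p,\,e^{2\pi il\psi(p)}\zeta\big).
\]
\end{definition}

The result is a braided surface, abstractly diffeomorphic to $D$, with the same boundary and branch points. Up to isotopy, the twisting can be concentrated near any core circle of the annulus. The annulus need not be embedded in $\Delta$, and this generality will be needed in Section~\ref{sec:bounding}.

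For the rest of this section and in Section~\ref{sec:solid}, fix a braided disk system $D$ and a tube for it. Write $\gamma=\gamma_0$ and
\[
V=S^1\times\{0\}\times\DD,\qquad T=\partial V,\qquad L=D\cap V=L_1\cup\dots\cup L_r.
\]
Orient each circle $L_i$ by increasing $s$, and let $j_i$ be its degree over $S^1$. Then $\sum j_i=m$.

Each $L_i$ bounds a disk $D_i\subset D$. The winding number of $\pi(\partial D_i)$ about a generic point counts the preimages of that point in $D_i$. After reversing both $s$ and $p$ if necessary, we obtain the first of the following normalizations.

\begin{enumerate}
\item[(N-1)] The winding numbers of $\gamma$ are nonnegative and not all zero. For each $i$ we have $\partial D_i=L_i$ as oriented curves, so $D_i$ leaves $L_i$ on the side $p>0$.
\item[(N-2)] The function $|\gamma|$ attains its maximum at a single parameter $s_0$, the maximum is nondegenerate, and the circle $|z|=|\gamma(s_0)|$ contains no critical value.
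\item[(N-3)] The winding number of the vector $\partial\varphi_{s,0}/\partial(\operatorname{Re}\zeta)$, as $s$ goes around $S^1$, is $1-\rot(\gamma)$.
\end{enumerate}
We arrange (N-2) by perturbing the core circle. We arrange (N-3) by substituting $e^{iks}\zeta$ for $\zeta$ with a suitable integer $k$, which only relabels the twists. By (N-1), the side $p<0$ of $\gamma$ near $s_0$ is the unbounded component of $\C\setminus\gamma$. Let
\[
x=[S^1\times\{0\}\times\{1\}],\qquad y=[\{s_0\}\times\{0\}\times\partial\DD]\qquad\text{in }H_1(T).
\]
The torus $T$ is totally real, and (N-3) gives $\mu(x)=\mu(y)=2$.

The disks $D_i$ are pairwise disjoint. Otherwise some $L_k$ would lie in the interior of some $D_i$. Then $\pi(D_i)$ would contain a neighborhood of $\gamma(s_0)$, including points of winding number zero.

\subsection{Intersection numbers}\label{sec:intersections}
Extend the tube slightly in the $\zeta$-direction. For small $\epsilon>0$, let
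\[
N=\{|p|\leq\epsilon,\ |\zeta|\leq1+\epsilon\}\cong S^1\times B^3,\qquad W=S^4\setminus\interior N,
\]
where $S^4=\C^2\cup\{\infty\}$. We call the parts $p=\epsilon$ and $p=-\epsilon$ of $\partial N$ its \emph{inner} and \emph{outer faces}.

By (N-3), the framed core of $N$ has the same class in $\pi_1(SO(4))$ as that of the model $(s,p,\zeta)\mapsto((1-p)e^{is},\zeta)$. The two framed circles are therefore isotopic in $\R^4$. This identifies $W$ with $D^2\times S^2$, compatibly with $\partial N=S^1\times S^2$ and with the orientations given by $s$ and by $\zeta$ on the inner face. The centers of the inner and outer faces correspond to the north and south poles of $S^2$.

For a relative 2-cycle $A$ in $W$, let $j(A)$ be the degree of $\partial A$ over $S^1$. Call $A$ \emph{inner} or \emph{outer} if its boundary lies in the corresponding face. Let $\kappa(A)$ be the intersection number of $A$ with $D^2\times\{\text{the opposite pole}\}$. For inner cycles $A,A'$ with disjoint boundaries and an outer cycle $O$, we have
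\begin{equation}\label{eq:pairing}
A\cdot O=j(A)\kappa(O)+j(O)\kappa(A),\qquad
A\cdot A'=\lk(\partial A,\partial A')+j(A)\kappa(A')+j(A')\kappa(A).
\end{equation}
Here $\lk$ is the linking number in the solid torus with longitude $x$. Both formulas follow by writing each cycle as $\kappa[S^2]$ plus a cycle missing the opposite pole.

Extend $D$ radially to a proper surface in $\C^2$ and add the point $\infty$. Its intersection with $W$ is the disjoint union of the inner cycles $D_i\cap W$, which we still call $D_i$, and an outer cycle $D_\out$ with $j(D_\out)=-m$.

\begin{proposition}\label{prop:framing}
We have $\kappa(D_\out)=0$ and $\kappa(D_i)=0$ for all $i$. Consequently,
\begin{enumerate}
\item $\lk(L_i,L_k)=0$ whenever $i\neq k$, and
\item a 2-chain in $X$ whose boundary lies on $T$ and has class $ax+by$ has intersection number $bm$ with $D$.
\end{enumerate}
\end{proposition}

\begin{proof}
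Put $\delta=\kappa(D_\out)/m$. Since $D_i\cdot D_\out=0$, formula \eqref{eq:pairing} gives $\kappa(D_i)=j_i\delta$. We show that $0\leq\delta<1$ and that $\delta$ is an integer.

\emph{Step 1: the writhe.} Write $j=j_1$ and $\kappa=\kappa(D_1)$. Let $e$ be the exponent sum of the closed braid $L_1\subset V$. The map $\pi|_{D_1}$ has $j\rot(\gamma)-1$ branch points. A constant vertical vector field on $\C^2$ gives a section of the normal bundle of $D_1$ with one positive zero at each of them. By (N-3), the normal Euler number of $D_1$ relative to the framing $\partial/\partial(\operatorname{Re}\zeta)$ is
\[
j\rot(\gamma)-1+j(1-\rot(\gamma))=j-1.
\]
By \eqref{eq:pairing}, this number also equals $e+2j\kappa$. Hence
\begin{equation}\label{eq:writhe}
e=j-1-2j\kappa.
\end{equation}

\emph{Step 2: the Thom conjecture.} Double $W$ to obtain $S^2\times S^2=W\cup W'$. For large $t$, adding $2tj(j-1)-e$ positive bands turns $L_1$ into the closure of $2t$ full twists on $j$ strands. We perform this cobordism in a collar of the inner face. The loop of $2t$ rotations is nullhomotopic in $SO(3)$, so the resulting link bounds $j$ disjoint sections of $W'=D^2\times S^2$.

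Completing one of these sections by a graph $\zeta=cz^{2t}$ in $W$ gives a closed section of square $2t$. Each of them therefore meets the south-pole section $t$ times algebraically. We have extended $D_1$ to a closed connected surface of bidegree $(j,\kappa+tj)$ and Euler characteristic $1-2tj(j-1)+e+j$. Inequality \eqref{eq:thom} now reads
\[
e+2(j-1)\kappa\leq j-1.
\]
This argument uses only that $D_1$ is a smooth disk in $D^2\times S^2$ bounded by a closed braid. We may thus apply it after a reflection of $S^2$ fixing the poles, which changes the signs of $e$ and $\kappa$. Together with \eqref{eq:writhe}, the two inequalities give $|j-1-2\kappa|\leq j-1$. Hence $0\leq\kappa\leq j-1$, and $0\leq\delta<1$.

\emph{Step 3: an outermost disk.} If some $j_i=1$, then $\delta=\kappa(D_i)$ is an integer. Suppose that all $j_i\geq2$. Let $\Delta'$ be the smallest disk centered at $0$ that contains $\gamma_{-\epsilon}$. By (N-2), it contains $\pi(N)$, and $\gamma_{-\epsilon}$ touches $\partial\Delta'$ at a single parameter $s_1$. The surface $D'=D\cap(\Delta'\times\C)$ is a union of disks. Indeed, each of its boundary circles bounds a disk in $D$, which lies over $\Delta'$ by the winding number count used for (N-1).

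The intersection of $D$ with the outer face is divided by its $m$ points at $s=s_1$ into $m$ arcs in $D'$. These arcs have disjoint interiors and have their endpoints on $\partial D'$. Choose an outermost one, say $\alpha$, which cuts off a half-disk $O\subset D'$ containing no other arc. Each $L_i$ contributes at least two arcs, so $O$ contains none of the $D_i$. Hence $O$ leaves $\alpha$ on the side $p<-\epsilon$, lies in $W$, and misses every $D_i$.

Join the endpoints of $\alpha$ by an arc $\eta$ in the disk $s=s_1$ of the outer face. The loop $(O\cap\partial D')\cup\eta$ lies in $\partial\Delta'\times\C$, and we cone it radially to $\infty$. Adding this cone to $O$ gives an outer cycle $\widehat O$ with boundary $\alpha\cup\eta$. It has $j(\widehat O)=-1$ and is disjoint from $D_1$. By \eqref{eq:pairing}, $\kappa(D_1)=j_1\kappa(\widehat O)$. Thus $\delta=\kappa(\widehat O)$ is an integer.

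We conclude that $\delta=0$. Statement (1) follows from $D_i\cdot D_k=0$. For (2), a disk $D^2\times\{\mathrm{pt}\}$ bounded by a pushoff of $x$ has zero intersection with each $D_i$ and with $D_\out$, by \eqref{eq:pairing}. A meridian disk of $V$ meets $D$ positively in $m$ points.
\end{proof}

\section{Solid tori in the complement of a braided disk system}\label{sec:solid}

The goal of this section is the following.

\begin{proposition}\label{prop:solid}
The torus $T$ bounds a smoothly embedded solid torus $V'\subset X\setminus D$ such that $V\cap V'=T$ and $V\cup V'$ is a hypersurface with a corner along $T$.
\end{proposition}

\subsection{Fibered almost complex structures}
Write $\zeta=(1-q)e^{i\theta}$ near $T$, so that $V=\{p=0,\ q\geq0\}$ there. Reparametrize $p$ near $0$ so that the area form $\omega_\Delta$ of the base pulls back to $ds\wedge dp$. This does not affect Section~\ref{sec:tubes}.

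For large $R$, choose a 1-form $\lambda$ on $\Delta\times\C$ such that $d\lambda$ is positive on the fibers, $\lambda=(1-q)d\theta$ near $T$, and $\lambda$ is the standard primitive of the area form of $\C$ where $|w|\geq R$. Such forms exist locally over the base, since the disks of the tube in any one fiber are disjoint. They can be patched by a partition of unity on $\Delta$.

Call an almost complex structure \emph{fibered} if it makes the fibers of $\pi$ holomorphic and induces their usual orientations and coorientations. Choose a fibered structure for which $D$ is holomorphic, $\pi$ is holomorphic near the singular fibers, and $J\partial_s=\partial_p$ and $J\partial_\theta=\partial_q$ near $T$. We take it to be standard where $|w|\geq R$. For large $K$ it is tamed by the exact symplectic form
\[
\omega=d\lambda+K\pi^*\omega_\Delta.
\]
After rescaling $p$, we have $\omega=ds\wedge dp+d\theta\wedge dq$ near $T$.

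Every structure of the form $J\partial_s=f_1\partial_p$, $J\partial_\theta=f_2\partial_q$ with $f_1,f_2>0$ is fibered and compatible with $\omega$. We may therefore modify $J$ near $T$ to satisfy \eqref{eq:cyl}. Replacing $\rho$ in \eqref{eq:cyl} by positive smoothings of $\rho$ gives the usual neck-stretching sequence $J_k\to J$. Each $J_k$ is a fibered tame structure on $X$ for which $D$ is holomorphic.

Finally, fix a small disk $U$ of regular values, away from $\gamma$, on which the winding number of $\gamma$ is positive. Perturb $J$, and with it each $J_k$, generically among fibered structures in $(U\times\{|w|<R\})\setminus D$. A simple curve of class $ax+by$ with $a>0$ has an injective point in this region at which it is not vertical. Perturbations vanishing on vertical vectors are unrestricted on the tangent line at such a point. The standard transversality argument thus shows that all these curves are regular.

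\begin{lemma}\label{lem:positive}
Let $u$ be a curve of class $ax+by$. Then $a,b\geq0$ and $a+b\geq1$. The image of $u$ lies in a fixed compact subset of $X$. If $a>0$, then $u$ misses the fibers over the closure of the unbounded component of $\C\setminus\gamma$.
\end{lemma}

\begin{proof}
The intersection number of $u$ with the fiber over $z\notin\gamma$ is $a$ times the winding number of $\gamma$ about $z$. Its intersection number with $D$ is $bm$, by Proposition~\ref{prop:framing}. Positivity of intersections gives $a,b\geq0$, and the class is nonzero because $u$ has positive area. It also shows that $u$ misses the fibers over the unbounded component. The maximum principle gives $|w|\leq R$. If $a>0$, then $u$ is not contained in a fiber, so any intersection with a fiber persists in nearby fibers. This proves the last claim.
\end{proof}

\subsection{Existence of a nonvertical curve}

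\begin{lemma}\label{lem:exists}
There is a curve of class $ax+by$ with $a>0$.
\end{lemma}

\begin{proof}
Pull back the bundle $X\to\interior\Delta$ to an open disk in $D$ slightly larger than $D_1$. The structure $J_k$ pulls back to a fibered structure, because $\pi$ is holomorphic near the singular fibers. The pulled-back bundle has a tautological holomorphic section $\sigma$. Over $\partial D_1$, the circles of $T$ form a torus $T'$ that surrounds $\sigma$ and maps to $T$. After a fiberwise compactly supported change of coordinates, independent of $k$, the section $\sigma$ is the zero section and $T'=\partial D_1\times\partial\DD$. Let $A$ be the relative class of $D_1\times\{1\}$, and let $A'$ be the class of a fiber disk.

We claim that $A$ is represented by a holomorphic disk with boundary on $T'$. We follow Gromov's continuation method \cite{Gro}. Join the given structure to a product structure through fibered structures that keep $\sigma$ holomorphic and are products for large $|w|$. They are all tamed by a product form with large base area, and $T'$ is Lagrangian for this form.

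Along the path, holomorphic disks with boundary on $T'$ stay over $D_1$ and have bounded $|w|$, as in Lemma~\ref{lem:positive}. Intersecting with a fiber and with $\sigma$ shows that their classes are nonnegative combinations of $A$ and $A'$. There are no holomorphic spheres. Hence no bubbling occurs in the class $A$. Disks in this class have degree one over the base, so they are somewhere injective. For the product structure, exactly one of them has a given point of $T'$ on its boundary, and it is regular. The usual cobordism and compactness argument proves the claim.

Mapping to $X$, we obtain for every $k$ a $J_k$-holomorphic disk with boundary on $T$, in a fixed class $j_1x+by$. These disks have the same area and lie in a fixed compact set. A subsequence converges to a holomorphic building of genus zero. The classes of its components in $X\setminus T$ add up to $j_1x+by$, so one of them has $a>0$.
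\end{proof}

\subsection{Minimal curves}
Among the curves with $a>0$, choose one that minimizes $a+b$ and, subject to this, minimizes the number $h$ of ends. Let $\M$ be the moduli space of curves whose ends have the same classes as this one. By minimality, all curves in $\M$ are simple. Thus $\M$ is a manifold of dimension $h-2+2(a+b)$.

\begin{lemma}\label{lem:compact}
The space $\M$ is compact and contains an immersed curve.
\end{lemma}

\begin{proof}
Consider a building that is the limit of a sequence in $\M$. The classes of its top-level components add up to $ax+by$. By Lemma~\ref{lem:positive} and minimality, there is exactly one nonconstant top-level component $u_\infty$.

Every nonconstant component of a lower level has a positive end, and the building has genus zero. The lower levels therefore consist of one sub-building for each end of $u_\infty$. Reeb orbits are homologically nontrivial in $T^3$, so each sub-building has a negative end. By minimality of $h$, it has exactly one. Its two ends are homologous and so have equal action, which forces it to consist of trivial cylinders. Nodes and ghost components are excluded because they would create genus. Hence the limit is $u_\infty\in\M$.

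Now choose $u\in\M$ with $c(u)$ minimal. By (H-1) and unique continuation, $K_u$ is the kernel of the map taking the normal component over any small immersed patch of $u$. Near $u$ these kernels have constant dimension, so they form a smooth subbundle of $T\M$. If $c(u)>0$, then there is a nonconstant path in $\M$ tangent to this subbundle. Along this path the patch only slides within itself. This is impossible, since simple curves with a common open patch are equal.
\end{proof}

\begin{lemma}\label{lem:planes}
The curves in $\M$ are immersed planes of class $x$, and $\as:\M\to S^1$ is a local diffeomorphism.
\end{lemma}

\begin{proof}
Here $d(u)=a+b-1-c(u)$. By (H-2), the map $\as$ is a submersion at each immersed curve.

\emph{Step 1: the class is $x$.} Suppose that $a+b\geq2$. Choose a regular value of $\as$ whose preimage $\M'$ contains an immersed curve. Since $\M'$ is compact, the evaluation map $\ev$ from its universal curve to $X\setminus T$ is proper. We compute the rank of $d(\ev)$ at a point $(u,z)$.

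The image of $d(\ev)$ contains the tangent line $(T_u)_z$. This is clear if $du(z)\neq0$. At a critical point, take a local holomorphic section of $T_u$ with any prescribed value at $z$, and cut it off where $du\neq0$. The resulting error is tangent to $u$, and is absorbed by a variation of the complex structure of the domain.

By (H-2), we have $d(u)\geq0$. If $d(u)=0$, then all normal components vanish and the rank is $2$. If $d(u)\geq1$, then evaluation of normal components at any $d(u)$ distinct points is injective, hence an isomorphism. In that case the rank is $4$, and this case occurs at the immersed curve. By Lemma~\ref{lem:sard}, the curves cover $X\setminus T$, contradicting Lemma~\ref{lem:positive}. Thus $(a,b)=(1,0)$.

\emph{Step 2: the map $\as$ is onto.} We now have $\dim\M=h$. The rank of $d(\as)$ is $h$ at immersed curves. At all other curves it is at most $h-2$, by (H-1). By Lemma~\ref{lem:sard}, the map $\as:\M\to(S^1)^h$ is onto.

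\emph{Step 3: there is one end.} Let the ends have classes $a_ix+b_iy$, so that $\sum a_i=1$. By Step 2, there is a curve $u\in\M$ for which every end with $a_i=0$ converges to the geodesic $s=s_0$. By Lemma~\ref{lem:positive}, we have $p>0$ at all points of $u$ near this geodesic. An end with $a_i\neq0$ passes through $s=s_0$ arbitrarily close to $T$, and $p$ has the sign of $a_i$ there. Hence no $a_i$ is negative.

Suppose that some $a_i=0$. Far out on this end, $p>0$, the function $q$ has constant sign, and $p/|q|\to0$. Let $\mathbf j$ be the complex structure of the domain. By \eqref{eq:cyl}, we have $dp\circ\mathbf j=\rho\,ds$ and $dq\circ\mathbf j=\rho\,d\theta$ on $u$. So both $p$ and $q$ solve the linear elliptic equation
\[
d\big(\rho^{-1}\,df\circ\mathbf j\big)=0.
\]
For small $\eta>0$, the solution $p-\eta|q|$ is positive on the circle bounding the end, and it tends to $0$ at the puncture. By the maximum principle it is nonnegative, contradicting $p/|q|\to0$.

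All the $a_i$ are therefore positive, so $h=1$ and $\dim\M=1$. Every curve in $\M$ is immersed by (H-1), and $\as$ is a local diffeomorphism by (H-2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:solid}]
Let $\M_0\cong S^1$ be a component of $\M$. Each plane $u\in\M_0$ misses $D$, since $u\cdot D=0$. It also misses $V$. Indeed, the end of $u$ approaches $T$ in the direction $(p,q)=(1,0)$, whereas $V$ leaves $T$ in the direction $(0,1)$. The number of intersections of $u$ with the holomorphic disk $\{s\}\times\{0\}\times\interior\DD$ is therefore independent of $s$. It vanishes at $s_0$ by Lemma~\ref{lem:positive}.

Let $u,u'\in\M_0$ have different asymptotic geodesics. For small $\epsilon$, they define inner cycles in $W$ of degree one, whose boundaries have linking number zero. Since they miss $D_\out$, formula \eqref{eq:pairing} and Proposition~\ref{prop:framing} give $\kappa(u)=\kappa(u')=0$. Hence $u\cdot u'=0$, and the two planes are disjoint.

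It follows that evaluation on the universal curve over $\M_0$ is injective. An intersection between two distinct local branches is isolated and positive, so it would persist after moving one branch to a nearby plane with a different geodesic. Evaluation is also an immersion, by (H-3).

Remove the region $\rho<\rho_1$ for small $\rho_1$. The truncated planes form an embedded solid torus disjoint from $D\cup V$. The planes converge smoothly to their asymptotic cylinders, uniformly and with derivatives in $u$. Since $\as$ is a local diffeomorphism, the boundary of this solid torus covers the $(s,\theta)$-torus. This boundary is connected and embedded in $T^2\times I$, where $I$ is a short arc of the circle $\rho=\rho_1$ about $(\rho_1,0)$. Its sheets are ordered by $I$, so there is only one. Thus it is a graph over $T^2$. Extending it radially in $(p,q)$ down to $T$ and smoothing gives $V'$.
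\end{proof}

\section{Bounding the monodromy by twisting}\label{sec:bounding}

Let $D$ be a braided disk system of degree $n\geq3$. Over a regular value $z$, the complement of $D$ in the fiber is a sphere $S_z$ with $n+1$ punctures, one of which is $\infty$. Parallel transport along a path of regular values identifies these surfaces up to isotopy.

Each domain $Z\subset S_z$ has an \emph{outer disk} in the fiber. If $Z$ is an annulus, this is the disk bounded by its core. If $Z$ contains the puncture $\infty$, it is a large round disk. Otherwise, it is the disk bounded by the component of $\partial Z$ that separates $Z$ from $\infty$. Let $m(Z)$ be the number of points of $D$ in the outer disk. For nonannular $Z$, we treat boundary components as punctures when forming $\Mod(Z)$, and we call all but the outer one \emph{inner punctures}.

\subsection{Twisting in one domain}

\begin{lemma}\label{lem:rotation}
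Suppose that the disks of a tube are the outer disks of a parallel family of nonannular domains $Z$, with holonomy $g\in\Mod(Z)$. If $g\neq1$ has finite order, then it permutes the inner punctures transitively.
\end{lemma}

\begin{proof}
Collapse the inner holes of $Z$ to points. The resulting closed braid in $V$ is periodic. By the theorem of Ker\'ekj\'art\'o and Eilenberg, it is isotopic to the braid traced by a rigid rotation through an angle $2\pi\vartheta$. Since $g\neq1$, we have $\vartheta\notin\Z$. If $L_i$ and $L_k$ follow inner punctures in different orbits, then $\lk(L_i,L_k)=\vartheta j_ij_k\neq0$. This contradicts Proposition~\ref{prop:framing}.
\end{proof}

\begin{lemma}\label{lem:centralizer}
Let $g$ be a holonomy as in Lemma~\ref{lem:rotation}, of finite or infinite order. Suppose that $g$ moves each of $c,c'\in\mathcal C(Z)$ a distance at most $\ell$, where $\ell\geq1$. Then $d_Z(c,fc')\leq C\ell$, where $C$ depends only on $n$, and $f$ is a power of $g$ if $g\neq1$ and a product of Dehn twists if $g=1$.
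\end{lemma}

\begin{proof}
If $g=1$, we use that the group generated by Dehn twists has finitely many orbits of curves.

If $g$ is pseudo-Anosov, then by (C-1) a bounded power of $g$ has a uniform quasi-axis. Its translation length is $O(\ell)$, and both $c$ and $c'$ lie within $O(\ell)$ of the axis. Translating along the axis gives $f$.

In the remaining cases we can take $f=1$. Suppose that $g$ is reducible of infinite order. Then a bounded power $g^N$ preserves a proper subdomain $Y$ and satisfies $d_Y(c,g^Nc)>E$ for all curves $c$ that cut $Y$. Here $Y$ is a pseudo-Anosov component if there is one, and a twisting annulus otherwise. By (C-2), both $c$ and $c'$ lie within $N\ell+1$ of $\partial Y$.

Suppose that $g\neq1$ has finite order. By Lemma~\ref{lem:rotation}, the quotient of $Z$ by $g$ is a triangle orbifold, so the centralizer of $g$ is finite. Liang \cite{Lia} proved that, for a finite subgroup with finite centralizer, the set of curves whose orbits have diameter at most six times the hyperbolicity constant has uniformly bounded diameter. Quasi-centers of the orbits of $c$ and $c'$ belong to this set. They lie within $O(\ell)$ of $c$ and $c'$, respectively.
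\end{proof}

Now let $Q$ be a compact connected oriented surface with nonempty boundary, immersed in the set of regular values. Suppose we are given a parallel family of domains $Z$ over $Q$, whose outer disks form an embedded copy of $Q\times\DD$ in $X$. Fix disjoint arcs that cut $Q$ into disks, with an endpoint on every boundary component. Choose a marking of the fiber over each endpoint. The \emph{length} of a path in $Q$ between two endpoints is the distance $d_Z$ between their markings, compared by parallel transport along the path.

\begin{lemma}\label{lem:one_domain}
Suppose that each segment of $\partial Q$ between consecutive endpoints has length at most $C_0$. After finitely many twists along tubes in $\interior Q\times\DD$, each of the arcs has length at most $C_1$. The constant $C_1$ depends only on $C_0$, on $n$, and on $Q$ with its arcs. The family $Z|_{\partial Q}$ still extends to a parallel family over $Q$.
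\end{lemma}

\begin{proof}
All implicit constants depend only on the data listed.

First suppose that $Z$ is an annulus. Up to bounded error, $d_Z$ is the absolute value of an integer twisting number, which is additive up to bounded error \cite[Sec.~2.4]{MM2}. The twisting numbers of the arcs define an integral 1-chain on the dual graph. Its boundary is bounded, as one sees by summing around each complementary disk. Only finitely many such boundaries occur, so the chain differs from an integral cycle by a bounded chain. Write this cycle as a sum of simple closed curves in $Q$. A $(0,l)$-twist over one of these curves changes the twisting number of each arc by $\pm l$ times their algebraic intersection number. Suitable twists therefore cancel the cycle.

Now suppose that $Z$ is not an annulus. We use two moves over a simple closed curve in $Q$ with holonomy $g$.
\begin{enumerate}
\item[(a)] Perform a $(\pm1,0)$-twist along the tube of outer disks. This pulls back the family by a Dehn twist of $Q$, and so changes parallel transport across the curve by $g^{\pm1}$.
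\item[(b)] If $g=1$, then each curve $c\subset Z$ bounds a tube inside $Q\times\DD$. A $(0,\pm1)$-twist along it changes parallel transport across the curve by a Dehn twist about $c$.
\end{enumerate}
These moves preserve the hypotheses. Apply them so as to minimize the sum $\Lambda$ of the lengths of the arcs. We may assume that $\Lambda\geq1$ and that $Q$ is not a disk. It suffices to show that $\Lambda=O(\sqrt\Lambda)$.

Represent each arc and each boundary segment by a geodesic in $\mathcal C(Z)$. Fill each complementary disk using the linear isoperimetric inequality. This gives a triangulation of $Q$ with $O(\Lambda)$ triangles and $O(1)$ boundary edges. Each vertex is labeled by a curve, and adjacent labels are a bounded distance apart after parallel transport. Make the triangles equilateral with unit sides, and attach a flat cylinder of height one to each boundary component. The total area is $O(\Lambda)$. The holonomy of a loop of flat length $\ell$ moves some curve a distance $O(\ell+1)$.

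If $\chi(Q)<0$, consider the complete hyperbolic metric in this conformal class on the interior. The cylinders have moduli bounded below, so the boundary of the convex core has bounded length. By Bers' theorem, there is a pants decomposition of bounded hyperbolic length \cite{Bus,Par}. By the collar lemma, each of its curves is the core of an annulus of modulus bounded below. The length-area inequality then gives a representative of flat length $O(\sqrt\Lambda)$.

Let $P$ consist of these curves together with the boundary-parallel ones. If $Q$ is an annulus, let $P$ be its core. In either case, the holonomy of each curve in $P$ moves some point of $\mathcal C(Z)$ a distance $O(\sqrt\Lambda)$. Dehn twists generate the mapping class group of $Q$ rel boundary. Using moves (a), we may thus assume that $P$ belongs to a fixed finite list.

We now use the following fact about a geodesic hyperbolic space \cite[Prop.~5.5]{BF}. If each of the isometries $g_1$, $g_2$, and $g_1g_2$ moves some point at most $\ell$, then a single point is moved at most $\ell+O(1)$ by both $g_1$ and $g_2$. Each pair of pants therefore has a point of $\mathcal C(Z)$ that is moved $O(\sqrt\Lambda)$ by the holonomies of two standard generators. For each boundary collar we use the projection of one of the given markings.

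Each curve of $P$ thus receives a point from either side, and its holonomy moves both a distance $O(\sqrt\Lambda)$. By Lemma~\ref{lem:centralizer}, moves (a) and (b) over this curve bring the two points within $O(\sqrt\Lambda)$ of each other. Each original arc is homotopic to a bounded product of boundary segments, standard generators, and paths crossing $P$ once. Its length is now $O(\sqrt\Lambda)$. Minimality gives $\Lambda=O(\sqrt\Lambda)$.
\end{proof}

\subsection{Induction on domains}
The \emph{size} of a nonannular domain $Z$ is the pair $(m(Z),\text{number of inner punctures})$. The size of an annulus is $(0,m(Z))$. We order sizes lexicographically. Counting enclosed points gives the following properties.
\begin{enumerate}
\item[(S-1)] If $Y\subsetneq Z$, then $Y$ is smaller than $Z$.
\item[(S-2)] Distinct domains of equal size either overlap or have disjoint outer disks.
\item[(S-3)] If $Z$ is nonannular, and $Y$ is disjoint from $Z$ and at least as large, then $Y$ is disjoint from the outer disk of $Z$.
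\end{enumerate}

\begin{proposition}\label{prop:bounded}
Let $D^1,D^2,\dots$ be braided disk systems with the same boundary and the same critical values. After finitely many twists of each $D^i$, infinitely many of them have the same braid monodromy.
\end{proposition}

\begin{proof}
For $n\leq2$ the monodromy is unique, so assume that $n\geq3$. Let $\Sigma$ be the complement in $\Delta$ of small open disks about the critical values, and fix a triangulation of $\Sigma$. For each $i$, choose a marking of the fiber over each vertex. Over $\partial\Delta$ we use the same markings for all $i$. The monodromy around each of the other boundary circles is a half-twist. We may therefore arrange that the markings at the ends of every boundary edge are a uniformly bounded distance apart.

Fix a nonprincipal ultrafilter on the indices $i$. For the rest of the proof, domains and markings are sequences indexed by $i$, and all statements hold for almost every $i$. A quantity is \emph{bounded} if some constant bounds it for almost every $i$.

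Over the universal cover $\widetilde\Sigma$, identify all fibers by parallel transport. Each vertex $v$ then has a marking $\nu_v$ of a single surface, and this assignment is equivariant under $\pi_1(\Sigma)$. A domain $Z$ is \emph{active} on the edge $[v,v']$ if $d_Z(\nu_v,\nu_{v'})$ is unbounded. No domain is active on a boundary edge.

If no domain is active on any edge, then (C-5) leaves finitely many possibilities for the monodromy of each standard generator of $\pi_1(\Sigma)$, modulo the center of the braid group. Each of these monodromies has exponent sum one, which determines the central factor. The proposition follows in this case.

Otherwise, let $\sigma$ be the largest size of an active domain, and let $\mathcal Z$ be the set of active domains of size $\sigma$. We will twist so that no domain of size at least $\sigma$ is active. There are finitely many sizes, so this suffices. By (C-4) and (S-1), only finitely many members of $\mathcal Z$ are active on each edge.

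\emph{Step 1: ordering the domains on an edge.} Suppose that $Y,Z\in\mathcal Z$ overlap and are both active on an edge with markings $\nu,\nu'$. By (C-3), exactly one of the following holds:
\begin{itemize}
\item $d_Z(\nu,\partial Y)$ and $d_Y(\nu',\partial Z)$ are bounded, in which case we write $Y\prec Z$; or
\item $d_Y(\nu,\partial Z)$ and $d_Z(\nu',\partial Y)$ are bounded, in which case $Z\prec Y$.
\end{itemize}
This is the time order of \cite{MM2}, and it is transitive. Indeed, if $Y\prec Z\prec Y'$, then $d_Z(\partial Y,\partial Y')$ is unbounded, so $Y$ and $Y'$ overlap. By (C-3), $d_Y(\partial Y',\partial Z)$ is bounded, and hence so is $d_Y(\nu',\partial Y')$.

On each edge, extend $\prec$ to a linear order. Mark one interior point for each active member of $\mathcal Z$, in this order. We make these choices equivariantly.

\emph{Step 2: constructing the tubes.} In each triangle, a domain $Z\in\mathcal Z$ is active on zero, two, or three edges. Join its marked points by an arc or a tripod inside their convex hull. These pieces form a graph $G_Z\subset\widetilde\Sigma$.

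We claim that $G_Y$ and $G_Z$ are disjoint if $Y$ and $Z$ overlap. Consider a triangle meeting both graphs, and call a vertex $v$ \emph{good} if $d_Z(\nu_v,\partial Y)$ is bounded. The domain $Z$ is inactive on any edge joining two good vertices. The good vertices therefore lie in one component $I$ of the boundary of the triangle minus the marked points of $Z$.

By (C-3), each edge on which $Y$ is active has a good endpoint. If $Z$ is also active on that edge, then the marked point of $Y$ lies between the good endpoint and the marked point of $Z$. So all marked points of $Y$ lie in $I$, and the two convex hulls are disjoint. This proves the claim.

Thicken each $G_Z$ slightly, take the disjoint union, and divide by $\pi_1(\Sigma)$. We obtain a compact surface $Q$, independent of $i$, immersed in the interior of $\Sigma$ away from the vertices. It carries a parallel family of domains. Where two sheets of $Q$ meet, their domains are distinct and do not overlap, so their outer disks are disjoint by (S-2). Using geodesic representatives for a smooth family of hyperbolic metrics on the fibers, we realize the outer disks as an embedded copy of $Q\times\DD$. If the domains contain $\infty$, then $Q$ is embedded and we use large round disks instead.

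The edges of the triangulation meet $Q$ in arcs that cut it into disks. Give each endpoint of an arc the marking of the vertex on its side, transported along the edge. Consecutive endpoints on $\partial Q$ correspond either to the same vertex, or to the ends of an edge on which the domain is inactive. So the boundary segments have bounded length, and we apply Lemma~\ref{lem:one_domain} to each component of $Q$.

\emph{Step 3: the effect on an edge.} Consider an edge with markings $\nu,\nu'$, and let $Z_1,\dots,Z_k$ be the members of $\mathcal Z$ that are active on it, in order. After twisting, the second marking is transported to $f_1\cdots f_k\nu'$ instead of $\nu'$. Here $f_l$ preserves $Z_l$ and is supported in its outer disk, and $d_{Z_l}(\nu,f_l\nu')$ is bounded. If $Z_l$ is an annulus, then $f_l$ is a power of the Dehn twist about its core.

Call a domain \emph{large} if its size is at least $\sigma$, and write $Z=Z_k$. We claim that $d_Y(\nu',f_k\nu')$ is bounded for every large $Y\neq Z$. If $Y$ is disjoint from $Z$, this follows from (S-3), or from the description of $f_k$ when $Z$ is an annulus. Otherwise $Y$ contains or overlaps $Z$, by (S-1). We show that $d_Y(\nu',\partial Z)$ is then bounded.
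\begin{itemize}
\item If $Y\supsetneq Z$, then $Y$ is inactive, and the bound follows from (C-2).
\item Suppose that $Y$ overlaps $Z$ and $d_Y(\nu',\partial Z)$ is unbounded. By (C-3), $d_Z(\nu',\partial Y)$ is bounded, so $d_Z(\nu,\partial Y)$ is unbounded. Applying (C-3) again, $d_Y(\nu,\partial Z)$ is bounded. Thus $Y$ is active and $Z\prec Y$, although $Z$ is last in the order.
\end{itemize}
The same bound applies to $f_k^{-1}Y$. Hence $d_Y(f_k\nu',\partial Z)$ is bounded as well, which proves the claim.

For the pair $(\nu,f_k\nu')$, the large active domains are therefore $Z_1,\dots,Z_{k-1}$, in the same order. The distances $d_{Z_l}(\nu,f_lf_k\nu')$ are still bounded for $l<k$. Repeating the argument with $f_{k-1},\dots,f_1$ shows that no large domain is active for $(\nu,f_1\cdots f_k\nu')$. This completes the induction.
\end{proof}

\section{Proofs of main results}

\subsection{Twisting does not change a disk system}

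\begin{proof}[Proof of Theorem~\ref{thm:twist}]
Normalize the tube as in Section~\ref{sec:tubes}, and let $V'$ be given by Proposition~\ref{prop:solid}. Round the corner of $V\cup V'$ to obtain a closed oriented hypersurface $Y\subset X$. It contains a slightly smaller concentric solid torus $V_0\subset V$ with $D\cap Y\subset\interior V_0$. The closure of $Y\setminus V_0$ is a solid torus. The action of $S^1\times S^1$ on $V_0$ that rotates $s$ and $\zeta$ therefore extends smoothly to $Y$.

Choose a bicollar $Y\times[-\epsilon,\epsilon]$ that agrees with the coordinates of the tube over $V_0$. For small $\epsilon$, it meets $D$ only in $V_0\times[-\epsilon,\epsilon]$. We may assume that the function $\psi$ of Definition~\ref{def:tube} is locally constant outside a compact subset of $(-\epsilon,\epsilon)$. Let $\Phi$ act on the level $Y\times\{p\}$ by the element $(2\pi k\psi(p),2\pi l\psi(p))$, and let it be the identity elsewhere. Then $\Phi$ is a compactly supported diffeomorphism of $X$, and $\Phi(D)$ is the $(k,l)$-twist of $D$. Now apply Lemma~\ref{lem:shrink}.
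\end{proof}

\subsection{Finiteness}
We first prove the braided version of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:braided}
A closed braid bounds only finitely many braided disk systems, up to smooth isotopy rel boundary.
\end{theorem}

\begin{proof}
Suppose that $D^1,D^2,\dots$ have the same boundary and are pairwise non-isotopic rel boundary. They have the same number of branch points, so after isotopies they have the same critical values. By Proposition~\ref{prop:bounded}, two of them have the same monodromy after twisting, and the twisted surfaces are then isotopic rel boundary. By Theorem~\ref{thm:twist}, so are the original surfaces, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Bennequin's theorem \cite{Ben}, the link is transversely isotopic to a closed braid. By Theorems~\ref{thm:braiding} and~\ref{thm:braided}, its disk fillings fall into finitely many classes under diffeomorphisms of $B^4$ that fix the boundary. By Lemma~\ref{lem:shrink}, fillings in the same class are smoothly isotopic rel boundary.
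\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:knot}]
A braided disk of degree $n$ has $n-1$ branch points. By Theorem~\ref{thm:braiding}, the boundary of a symplectic disk therefore has self-linking number $-1$. Guyard \cite[Thm.~0.6]{Guy} proved that a knot type has only finitely many transverse representatives with a given self-linking number; see also \cite[Sec.~5]{KN}. Choose a closed braid for each of them.

By Theorems~\ref{thm:braiding} and~\ref{thm:braided}, the disks fall into finitely many classes under orientation-preserving diffeomorphisms of $B^4$. By Cerf's theorem \cite{Cer}, each such diffeomorphism is isotopic to one that fixes the boundary. Lemma~\ref{lem:shrink} completes the proof.
\end{proof}

\section{Questions and future directions}\label{sec:questions}

\subsection{Symplectic isotopy}
Symplectic isotopy classes of fillings correspond to Hurwitz orbits of factorizations \cite[Thm.~14.1]{LLS}. The isotopy in Theorem~\ref{thm:twist} need not pass through braided surfaces, although the solid torus used to build it is foliated by holomorphic planes.

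\begin{question}
Does twisting a braided disk system along a tube preserve the Hurwitz orbit of its factorization?
\end{question}

By Proposition~\ref{prop:bounded}, a positive answer would give finiteness of disk fillings up to symplectic isotopy.

\subsection{Effective bounds}
Our argument uses an ultrafilter and gives no estimate for the number of disks. The examples of \cite{LT} grow exponentially under connected sum.

\begin{problem}
Bound the number of disk fillings of a closed braid in terms of its word length, and find an algorithm that lists a representative of each isotopy class.
\end{problem}

\end{document}
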